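\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\N{\mathbb N}
\def\g{\mathfrak g}\def\V{\mathcal V}\def\M{\mathcal M}
\def\X{\mathcal X}\def\I{\mathcal I}\def\cO{\mathcal O}\def\cH{\mathcal H}
\def\bd{\mathbf d}
\DeclareMathOperator{\str}{str}\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Ad}{Ad}

\title{Associated varieties of simple affine vertex superalgebras\\ of $\mathfrak{gl}(m|n)$ at all levels}
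\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the associated variety of the simple affine vertex superalgebra of $\mathfrak{gl}(m|n)$ for all $m,n$ and at every level, including the non-admissible levels and the critical level. It is always irreducible and is the image of an explicit bundle over a partial flag variety. As applications, we classify the quasi-lisse levels of $\mathfrak{sl}(m|n)$, $m\neq n$, and the parabolic free field realizations with simple image.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The \emph{associated variety} $X_\V$ of a vertex superalgebra $\V$ is the maximal spectrum of its $C_2$-algebra \cite{Ar1}. It governs finiteness properties of $\V$-modules \cite{AK,HLi}, and it is expected to be the Higgs branch whenever $\V$ comes from a four dimensional superconformal field theory \cite{BR}. A basic problem is to compute it for simple affine vertex superalgebras.

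For Lie algebras, the answer at admissible levels is a nilpotent orbit closure \cite{Ar2}. Closures of sheets were found at certain non-admissible levels by Arakawa and Moreau \cite{AM}, who conjectured that associated varieties of simple vertex operator algebras are equidimensional. Arakawa, Futorny and K\v{r}i\v{z}ka \cite{AFK} explained these examples, and found others, by means of parabolic free field realizations. Shan, Yan and Zhao \cite{SYZ1,SYZ2} then proposed a general answer in simply-laced types. Adamovi\'c, Dai and Sun \cite{ADS} classified the quasi-lisse levels, and Jin \cite{Jin} computed the variety for $\mathfrak{sl}_m$ at all levels.

Much less is known in the presence of isotropic odd roots. The levels with simple vacuum module are classified \cite{GK,HR}, modules at admissible levels have been studied in \cite{GS,LW}, and the variety has been computed in special cases such as $\mathfrak{psl}(n|n)$ at level $1$ \cite{FS}. In this paper we solve the problem for $\mathfrak{gl}(m|n)$ with no restriction on the rank or on the level.

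\smallskip
Let $E=\C^{m|n}$, $N=m-n$ and $\g=\mathfrak{gl}(E)$. For $\kappa\in\C$, let $\V_\kappa(E)$ be the simple affine vertex superalgebra attached to the form
\begin{equation}\label{form}
B_\kappa(a,b)=(\kappa-N)\str(ab)+\str(a)\str(b),
\end{equation}
and let $X_\kappa(E)\subset\g_{\bar0}=\mathfrak{gl}_m\oplus\mathfrak{gl}_n$ be its associated variety. Thus $\kappa=k+h^\vee$ is the shifted level of $\mathfrak{sl}(m|n)$. Interchanging $m$ and $n$ changes the sign of $\kappa$, and $X_\kappa(E)=\g_{\bar 0}$ for $\kappa\notin\Q$. So only $\kappa\in\Q_{\ge0}$ needs attention.

Let $q\in\N$, and let $\bd=(d_1,\dots,d_t)$ be a list of graded dimensions with sum $(m|n)$. We write $\X_q(\bd)$ for the set of $x\in\g_{\bar0}$ which preserve a flag $E=F^0\supset\dots\supset F^t=0$ of graded subspaces such that
\[
\dim F^{i-1}/F^i=d_i\qquad\text{and}\qquad (x-c_i)^qF^{i-1}\subset F^i\quad\text{for some }c_i\in\C .
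\]
For $p\in\N$ we put
\begin{equation}\label{list}
\bd_p(E)=\begin{cases}
\big((p+n|n),\,(p|0)^b,\,(r|0)\big)&\text{if }N-p=bp+r\ge0,\ 0\le r<p,\\
\big((m|n'),\,(0|1)^{n-n'}\big)&\text{if }N<p,\ n'=\max(m-p,0).
\end{cases}
\end{equation}
Exponents denote repetition, and zero entries are omitted.

\begin{main}[Theorem \ref{thm:main}]
If $\kappa=p/q$ with $p,q\in\N$ coprime, then $X_\kappa(E)=\X_q(\bd_p(E))$.
\end{main}

For $n=0$ this is Jin's theorem, of which we obtain another proof. For $n>0$ and $N\ge p$ the odd part of $E$ lies entirely in one block, where it is tied to $p+n$ even dimensions. Together with the critical level, this gives the following.

\begin{main}[Theorem \ref{thm:crit}, Corollary \ref{cor:ql}]
For $m\ge n$, the variety $X_0(E)$ consists of those $x$ which act nilpotently on a stable subspace $E'$ of dimension $(N|0)$ and by a scalar on $E/E'$. Hence $X_\kappa(E)$ is irreducible for all $m,n,\kappa$. For $m>n\ge1$, the simple affine vertex superalgebra of $\mathfrak{sl}(m|n)$ of level $k$ is quasi-lisse if and only if $k=-N+N/q$ with $q\in\N$ coprime to $N$.
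\end{main}

A decomposition $E=E_1\oplus\dots\oplus E_t$ gives a homomorphism from the universal affine vertex superalgebra to $\M_{\mathfrak u}\otimes\bigotimes_i\V_\kappa(E_i)$, where $\M_{\mathfrak u}$ is a $\beta\gamma bc$-system. The type $A$ realizations of \cite{AFK} are of this form.

\begin{main}[Theorem \ref{thm:ff}]
For $\kappa=p/q$ as above, the image of this homomorphism is simple if and only if $(\dim E_1,\dots,\dim E_t)$ is obtained by merging entries of $\bd_p(E)$.
\end{main}

The proof in \cite{Jin} starts from generators of the maximal ideal. We do not use generators, and we prove the two inclusions separately.

For the lower bound we combine spectral flow with odd reflections to construct an unbounded family of highest weight modules. Its asymptotic direction is a semisimple point of $X_\kappa(E)$, and such a point allows parabolic induction. For maximal parabolics of Lie algebras the last principle is due to \cite{ADS}; we derive it from a general lemma on unramified homomorphisms.

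For the upper bound we interpolate the admissible singular vectors of Kac and Wakimoto \cite{KW} in the rank, in the spirit of \cite{De,Et}. Their symbols are rectangular Jack polynomials, as for the Virasoro algebra \cite{MY}. In identifying the symbols we follow Jin's use of a circular Schechtman--Varchenko integral \cite[Section 4]{Jin}, \cite{SV}. We then analyse their zeros by a reduction procedure which removes one column of a Jordan diagram at a time.

From the recent work on Lie algebras we use only Lemma 2.1 and the type $A$ case of Theorem 1.1 of \cite{ADS}; both are recalled where needed. The other basic Lie superalgebras, including $\mathfrak{psl}(n|n)$, are not treated here.

\smallskip
The ground field is $\C$. We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. The parity shift of $E$ is $\Pi E$, and $\sdim E=m-n$.

\section{Affine vertex superalgebras and block varieties}

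This section fixes notation and collects elementary facts about the two sides of Main Theorem A.

\subsection{Affine vertex superalgebras}

For a vertex superalgebra $\V$, let $R_\V=\V/\operatorname{span}\{a_{(-2)}b\}$ and let $\sigma\colon\V\to R_\V$ be the projection. We call $\sigma(v)$ the \emph{symbol} of $v$. A point of $X_\V$ is an algebra homomorphism $R_\V\to\C$.

Let $\V^\kappa(E)$ be the universal affine vertex superalgebra of $(\g,B_\kappa)$. We write $a_i=a_{(i)}$ for $a\in\g$, and call a vector \emph{singular} if it is killed by all $a_i$ with $i>0$. Let $\I$ be the maximal proper graded ideal, so that $\V_\kappa(E)=\V^\kappa(E)/\I$. It contains every singular vector of positive degree. The supertrace identifies $R_{\V^\kappa(E)}=S(\g)$ with the polynomial functions on $\g$. Then $X_\kappa(E)$ is the zero set of $\sigma(\I)$ in $\g_{\bar0}$. It is a cone stable under $G=GL_m\times GL_n$.

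If $N\ne0$, then $\V_\kappa(E)$ is the simple affine vertex superalgebra of $\mathfrak{sl}(m|n)$ of level $\kappa-N$, tensored with a Heisenberg algebra when $\kappa\neq0$. The associated variety for $\mathfrak{sl}(m|n)$ is therefore the supertraceless part of $X_\kappa(E)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[i)] We have $X_\kappa(E)=X_{-\kappa}(\Pi E)$.
\item[ii)] If $\kappa\ne0$, then $X_\kappa(E)$ is stable under adding scalars.
\item[iii)] If $\kappa\notin\Q$, or if $\kappa>0$ and $m=0$, then $X_\kappa(E)=\g_{\bar0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The form \eqref{form} is unchanged when $\kappa$, $N$ and $\str$ all change sign.

ii) Since $B_\kappa(\mathrm{id},a)=\kappa\str a$, the mode $\mathrm{id}_1$ induces on $S(\g)$ the derivative in the direction $\kappa\,\mathrm{id}$. This derivation preserves $\sigma(\I)$.

iii) Suppose $\I\ne0$, and take a highest weight vector of weight $\lambda$ in its lowest degree $d>0$. The Sugawara formula gives $2\kappa d=(\lambda,\lambda+2\rho)$, where the form is induced by the supertrace. The right side is an integer, and it is non-positive if $m=0$. Hence $\I=0$.
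\end{proof}

\subsection{Block varieties}

The set $\X_q(\bd)$ is the $G$-saturation of an irreducible closed subset stable under a parabolic subgroup. So it is closed and irreducible. Its elements with distinct $c_i$ are dense and conjugate to block diagonal matrices, so it does not depend on the order of the entries of $\bd$.

Let $\nu_q(d)=(q,\dots,q,d\bmod q)$ be the largest partition of $d$ with parts at most $q$. For purely even $E$, the nilpotent elements of $\X_q(\bd)$ form the closure of an induced orbit. Its Jordan type is the row-wise sum $\sum_i\nu_q(d_i)$, see \cite[Chapter 7]{CM}.

\begin{lemma}\label{lem:flag}
Let $d_1\ge\dots\ge d_t>d_{t+1}=0$, and let $y$ be a nilpotent operator on an even space of dimension $\sum d_i$. Suppose that $\rk y^{iq}\le d_{i+1}+\dots+d_t$ whenever $d_i>d_{i+1}$. Then $y\in\X_q(d_1,\dots,d_t)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Jordan type of $y$. Given $h\in\N_0$, let $i$ be the number of entries greater than $hq$. The first $iq$ columns of $\lambda$ contain at least $d_1+\dots+d_i$ boxes. Hence $\lambda$ has at least $\sum_{l\le i}(d_l-hq)$ boxes below row $h$. This is the number of boxes of $\sum_l\nu_q(d_l)$ below row $h$. So $\lambda\le\sum_l\nu_q(d_l)$ in the dominance order.
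\end{proof}

\section{Feigin--Frenkel homomorphism and Zhu's algebra modules}

Here we construct points of $X_\kappa(E)$.

\subsection{Unramified homomorphisms}

\begin{lemma}\label{lem:descent}
Let $\Phi\colon\V\to\mathcal W$ be a homomorphism of vertex superalgebras. Let $\phi$ be a point of $X_{\mathcal W}$, with maximal ideal $\mathfrak m$, such that $\V\to R_{\mathcal W}/\mathfrak m^2$ is surjective. If $\mathcal J$ is an ideal of $\V$ and $\phi(\Phi(\mathcal J))=0$, then $\phi$ vanishes on the ideal of $\mathcal W$ generated by $\Phi(\mathcal J)$.
\end{lemma}

\begin{proof}
Regard $\phi$ as a functional on $\mathcal W$. Then $\phi\, a_{(-1)}=\phi(a)\phi$, and $\phi\, a_{(i)}=0$ for $i\le-2$. Let $M$ be the span of all functionals $\phi\, a^1_{(i_1)}\cdots a^r_{(i_r)}$ with $a^l\in\mathcal W$. Let $M_d$ be the span of those with $\sum(i_l+1)\le d$.

A supercommutator of two modes has smaller degree than their product. By moving negative modes to the left, we get $M_d=0$ for $d<0$ and $M_0=\C\phi$. Let $A_d(a)$ be the operator of degree $d$ induced by $a_{(d-1)}$ on $\gr M$. These operators supercommute, they vanish for $d<0$, and $A_0(a)=\phi(a)$. The formulas for the modes of a derivative and of a normally ordered product give
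\[
A_d(Ta)=0,\qquad A_d(a_{(-1)}b)=\sum_{i=0}^dA_i(a)A_{d-i}(b).
\]
So $A_d(a)$ depends only on $\sigma(a)$. If $\sigma(a)\in\mathfrak m^2$, it is a sum of products of operators $A_i$ with $0<i<d$. By induction on $d$, every $A_d(a)$ is a polynomial in the operators $A_i(\Phi(v))$, $v\in\V$.

It follows that $M$ is generated from $\phi$ by the modes of $\Phi(\V)$. These modes preserve $\Phi(\mathcal J)$, so all elements of $M$ vanish on $\Phi(\mathcal J)$. This is the assertion.
\end{proof}

\subsection{Parabolic induction}

Let $E=E_1\oplus\dots\oplus E_t$, and let $\g=\bar{\mathfrak u}\oplus\mathfrak l\oplus\mathfrak u$ be the corresponding block decomposition. Let $\M_{\mathfrak u}$ be the Weyl vertex superalgebra of $\mathfrak u$. The Feigin--Frenkel homomorphism \cite{Fr} takes the form
\begin{equation}\label{FF}
\Phi\colon\V^\kappa(E)\to\M_{\mathfrak u}\otimes\V^\kappa(E_1)\otimes\dots\otimes\V^\kappa(E_t).
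\end{equation}
The same $\kappa$ occurs on both sides, because $B_\kappa$ plus half the Killing form equals $\kappa\str(ab)$.

For $t=2$, explicit formulas are given in \cite[Section 3.5]{AFK}. They and the relations they satisfy are contractions of tensors, with coefficients polynomial in $\kappa$, $\dim E_1$ and $\dim E_2$. So they remain valid for superspaces, with dimensions replaced by superdimensions. On $C_2$-algebras they induce the pullback along
\[
\mu\colon\mathfrak u\times\bar{\mathfrak u}\times\mathfrak l\to\g,\qquad \mu(u,\bar u,y)=\Ad(e^u)(y-\bar u).
\]
For general $t$ we compose these homomorphisms, and we still have $\mu(0,\bar u,y)=y-\bar u$.

We say that $s\in\g_{\bar0}$ \emph{defines} the decomposition if it acts on the $E_i$ by distinct scalars. In that case $\operatorname{ad}s$ is invertible on $\mathfrak u$, and so the differential of $\mu$ at $(0,0,s)$ is bijective.

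\begin{proposition}\label{prop:ind}
Let $s$ define the decomposition. Let $\mathcal J\subset\V^\kappa(E)$ be a graded ideal whose symbols vanish at $s$. Then $\mathcal J$ is killed by the induced homomorphism
\[
\bar\Phi\colon\V^\kappa(E)\to\M_{\mathfrak u}\otimes\V_\kappa(E_1)\otimes\dots\otimes\V_\kappa(E_t).
\]
In particular, if $s\in X_\kappa(E)$, then $X_\kappa(E)$ contains $\prod_iX_\kappa(E_i)+\bar{\mathfrak u}_{\bar0}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:descent} at the point $(0,0,s)$, the ideal generated by $\Phi(\mathcal J)$ is proper. As $\M_{\mathfrak u}$ is a Fock module over a Weyl superalgebra, this ideal has the form $\M_{\mathfrak u}\otimes\mathcal J'$. The proper graded ideal $\mathcal J'$ of $\bigotimes\V^\kappa(E_i)$ vanishes in the unique simple graded quotient $\bigotimes\V_\kappa(E_i)$. For the last claim, take $\mathcal J=\I$ and pass to associated varieties.
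\end{proof}

The next statement is the super version of a theorem of Arakawa, Jiang and Moreau \cite{AJM}.

\begin{corollary}\label{cor:symbol}
If $\kappa\neq0$, then every non-zero graded ideal $\mathcal J$ of $\V^\kappa(E)$ satisfies $\sigma(\mathcal J)\ne0$.
\end{corollary}

\begin{proof}
Take all $E_i$ to be lines. Then the $\V^\kappa(E_i)$ are simple Heisenberg algebras, so $\bar\Phi=\Phi$. By Proposition \ref{prop:ind}, it suffices to show that $\Phi$ is injective. The associated graded map for Li's filtration \cite{Li2} is the pullback along the map of arc superspaces induced by $\mu$. It is injective, because each finite jet map has bijective differential at the constant jet $(0,0,s)$. Li's filtration on $\V^\kappa(E)$ is separated, so $\Phi$ is injective.
\end{proof}

\subsection{Highest weight modules}

The Zhu algebra of $\V_\kappa(E)$ is $U(\g)/I$ for a $G$-stable ideal $I$ with $\sigma(\I)\subset\gr I$. Choose an ordered homogeneous basis of $E$. Put $\varepsilon_i=1$ if its $i$-th vector is even and $\varepsilon_i=-1$ if it is odd. We encode a highest weight $\lambda$ by the \emph{word} $(a_1,\dots,a_{m+n})$, where
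\[
a_i=\varepsilon_i\lambda(E_{ii})+\tfrac12\Big(\sum_{l>i}\varepsilon_l-\sum_{l<i}\varepsilon_l\Big).
\]
Each letter carries the parity of its basis vector. A word is \emph{allowed} if $I$ kills the simple highest weight module $L(\lambda)$. The word of the trivial module is allowed.

\begin{lemma}\label{lem:moves}
The following operations preserve allowed words.
\begin{enumerate}
\item[i)] Move the first letter to the end and subtract $\kappa$ from it.
\item[ii)] Exchange adjacent letters of opposite parity and different values. For equal values, replace $(a^{\rm even},a^{\rm odd})$ by $((a+1)^{\rm odd},(a+1)^{\rm even})$, or conversely.
\item[iii)] Exchange adjacent letters of the same parity whose difference is not an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $v$ be the highest weight vector of the simple positive energy $\V_\kappa(E)$-module with top component $L(\lambda)$. Twist this module by the spectral flow under which $(E_{1l})_i$ and $(E_{l1})_i$ act as $(E_{1l})_{i-1}$ and $(E_{l1})_{i+1}$ for $l>1$. The result is again a $\V_\kappa(E)$-module \cite{Li1}.

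In the twisted module $v$ is killed by all positive modes. It is a highest weight vector for the basis with the first vector moved to the end, of weight $\lambda-B_\kappa(E_{11},\cdot)$. We have $\varepsilon_iB_\kappa(E_{11},E_{ii})=(\kappa-N)\delta_{i1}+\varepsilon_1$. Reordering the basis adds $\varepsilon_1-N\delta_{i1}$ to $a_i$. The total change of $a_i$ is therefore $-\kappa\delta_{i1}$.

ii) This is the odd reflection rule \cite[Section 1.4]{CW}. The module is unchanged.

iii) Let $\mathfrak k$ be the Levi subalgebra of the simple even root $\alpha$ in question, with centre $\mathfrak z$. The submodule $IL(\lambda)$ is zero if and only if it has no component in the top $\mathfrak z$-weight space $L_{\mathfrak k}(\lambda)$. This holds if and only if the Harish-Chandra projection of $I^{\mathfrak z}$ to $U(\mathfrak k)$ kills $L_{\mathfrak k}(\lambda)$. Finally, $L_{\mathfrak k}(\lambda)$ and $L_{\mathfrak k}(s_\alpha\cdot\lambda)$ are Verma modules with the same central character, so they have the same annihilator.
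\end{proof}

\begin{proposition}\label{prop:nil}
If $\kappa=p/q$ with $p,q\in\N$ coprime, then $X_\kappa(E)$ contains every $x\in\g_{\bar0}$ with $(x-c)^q=0$ for some $c\in\C$.
\end{proposition}

\begin{proof}
Record only the parity of each letter and its class modulo $\Z$. By ii) and iii) these records can be permuted at will. By i) the class of any letter can be changed by $-\kappa$, which has order $q$ in $\C/\Z$. The letters of the trivial module lie in one class. So there is an allowed word whose even letters are spread as evenly as possible over $q$ classes, with each class contiguous, and whose odd letters are arranged in the same way. Let $\lambda$ be its weight.

Filter $L(\lambda)$ starting from its highest weight vector. Then $\gr L(\lambda)$ is finite over $S(\g_{\bar0})$ and is killed by $\sigma(\I)$. So its support lies in $X_\kappa(E)$. This support contains that of the $\g_{\bar0}$-subquotient $L_{\g_{\bar0}}(\lambda)$.

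The even roots integral for $\lambda$ are those of a standard Levi subalgebra of $\g_{\bar0}$. By the linkage principle, $L_{\g_{\bar0}}(\lambda)$ is parabolically induced from that subalgebra. Hence its support contains the nilradical of the parabolic. In each factor of $\g_{\bar0}$ there are $q$ blocks, possibly empty, of nearly equal size. So the $G$-saturation of the nilradical is $\{x;\,x^q=0\}$. Now apply Lemma \ref{lem:basic}\,ii).
\end{proof}

\begin{proposition}\label{prop:ss}
Let $m,n\ge1$. Suppose either that $\kappa=p/q$ with $p,q\in\N$ coprime, or that $\kappa=p=0$, $q=1$ and $m\ge n$. Put $m'=\min(m,n+p)$ and $n'=\max(m'-p,0)$. Write $E=E_1\oplus E_2$ with $\dim E_1=(m'|n')$. Then $X_\kappa(E)$ contains a non-zero element defining this decomposition.
\end{proposition}

For $p>0$, the pair $(m'|n')$ is the first entry of $\bd_p(E)$. The space $E_2$ is purely even or purely odd.

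\begin{proof}
Order the basis with the odd vectors first. Up to a common additive constant, the word of the trivial module has odd letters $1-n,\dots,-1,0$, followed by even letters $0,-1,\dots,1-m$.

Move all odd letters to the end by i). Then return them to the front by ii), the leftmost one first. We call $q$ repetitions of this a \emph{cycle}. During the first $q-1$ returns, the odd letters are not congruent to the even ones modulo $\Z$, so the returns change no values. Before the last return, every odd letter has decreased by $p$. In the last return an odd letter meets the even letters in increasing order. If it equals the bottom of a run of consecutive even letters, it raises the whole run by one and emerges equal to the new top.

We claim that after $h$ cycles:
\begin{itemize}
\item the $m'$ largest even letters and the $n'$ largest odd letters have increased by $hn'$;
\item the other even letters are unchanged;
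\item the other odd letters have decreased by $hp$.
\end{itemize}
Assume this for $h$, and consider the last return of the next cycle. The $n-n'$ small odd letters occur only if $m'=m$. They are at most $-n'-p\le-m$, so they meet no equal letter. If $n'>0$, the first large odd letter is $hn'+1-n'-p=hn'+1-m'$. This is the bottom of the run of large even letters. So it raises the run by one and becomes $hn'+1$. Each following odd letter equals the new bottom and behaves in the same way. This proves the claim.

We have found infinitely many allowed weights on a line. Its direction is $\str(s\,\cdot)$, where $s$ acts on $E_1$ by $n'$, and on $E_2$ by $0$ or $-p$ according as $E_2$ is even or odd. If $E_2$ is even, then $n'=n>0$. So $s$ is non-zero and defines the decomposition.

Let $f\in\sigma(\I)$ be homogeneous of weight zero. It is the top term of a weight zero element of $I$. The Harish-Chandra projection of that element vanishes on the line, and so $f(s)=0$. Elements of non-zero weight vanish at $s$ automatically.
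\end{proof}

\section{Singular vectors and their symbols}

We now find equations for $X_\kappa(E)$ and develop a calculus for their zeros. Throughout this section $\kappa\ne0$ and $\beta=1/\kappa$.

\subsection{Rectangular Jack polynomials}

Fix $j\in\N$. For $\beta\in\N$ and a Laurent polynomial $F(z_1,\dots,z_j)$, let $\langle F\rangle$ be the constant term of $F\prod_{a\ne b}(1-z_a/z_b)^\beta$, normalized by $\langle1\rangle=1$. By orthogonality of Jack polynomials, $\langle F\rangle$ is a rational function of $\beta$. It depends only on the component of $F$ of total degree zero, so it extends to Laurent series in the $z_a^{-1}$. For $w\in\N_0$ put
\[
Q_{j,w}(e_0,e_1,\dots)=\Big\langle\prod_{a=1}^j\ \sum_{l\ge0}e_lz_a^{w-l}\Big\rangle .
\]
Its monomials have $j$ factors with indices summing to $jw$, and $e_w^j$ has coefficient $1$. Moreover,
\begin{equation}\label{shift}
Q_{j,0}=e_0^j,\qquad Q_{j,w}(0,e_1,e_2,\dots)=Q_{j,w-1}(e_1,e_2,\dots).
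\end{equation}

Take $e_0=1$ and let the $e_l$ be the elementary symmetric functions. The dual Cauchy identity and orthogonality \cite[VI.5, VI.10]{Mac} identify $Q_{j,w}$ with the monic Jack function $P^{(\beta)}_{(j^w)}$. Its product with $\prod_{i=0}^{j-1}\prod_{l=1}^w(i\beta+l)$ is polynomial in $\beta$ by \cite{KS}. We call $(j,w)$ \emph{regular} if this double product is non-zero; then $Q_{j,w}$ is defined. In particular,
\begin{equation}\label{regular}
\text{for $\kappa=\pm p/q$ in lowest terms, $(j,w)$ is regular if $j\le p$ or $w<q$.}
\end{equation}

It is convenient to use integral notation. Put $\Delta=\prod_{a<b}(z_a-z_b)^{2\beta}$ and $\Delta'=\Delta\prod_az_a^{-(j-1)\beta-1}$, and set $\oint\Delta'F=\langle F\rangle$. If $F_1,\dots,F_j$ are permuted along with the variables, then $\sum_a\partial_{z_a}(\Delta'F_a)$ is again of the form $\Delta'F$, and
\begin{equation}\label{stokes}
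\oint\sum_a\partial_{z_a}(\Delta'F_a)=0 .
\end{equation}
Indeed, for $\beta\in\N$ the functional $\oint$ is a multiple of the residue, and the identity is rational in $\beta$.

\subsection{Data and their polynomials}

Let $\cO(E)=S(E\oplus E^*)$ be the superalgebra of polynomials in a covector $\xi$ and a vector $\eta$. For $x\in\g_{\bar0}$, let $E(c)$ be the generalized eigenspace with eigenvalue $c$. Put $A(\nu)=\C[y]/(y^{1-\nu})$ if $\nu\in-\N_0$, and $A(\nu)=\C[y]$ otherwise. Note that $A(0)=\C$.

\begin{definition}
A \emph{datum of type $(j,w)$} is a triple $D=(E,x,(N_c)_{c\in\C})$. Here $x$ is an even operator on a finite-dimensional superspace $E$, and the $N_c$ are complex numbers, almost all zero, with $\sum_cN_c=w\kappa-j+1$. We put $\nu_c=N_c-\sdim E(c)$. If all $\nu_c$ vanish, we call $D$ \emph{the datum of $x$}.
\end{definition}

One may think of $\nu_c$ as a virtual multiplicity added to the eigenvalue $c$. We work in the algebra $\cO(E)\otimes\bigotimes_cA(\nu_c)$, and write $y_c$ for the generator of $A(\nu_c)$. Define $R(z)$ and $e_l$ by
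\[
R(z)=\xi(z-x)^{-1}\eta+\sum_c\frac{y_c}{z-c},\qquad
\sum_{l\ge0}e_lz^{-l}=zR(z)\prod_c(1-c/z)^{\beta N_c}.
\]
Thus $e_0=\xi\eta+\sum_c y_c$. We put
\[
P(D)=Q_{j,w}(e_0,e_1,\dots),\qquad \bar P(D)=Q_{j,w-1}(e_1,e_2,\dots),
\]
provided that $(j,w)$, respectively $(j,w-1)$, is regular. When both are defined, they agree modulo $e_0$ by \eqref{shift}. We say that $D$ is \emph{null} if its type is regular and $P(D)=0$.

Put $\Psi=\Delta\prod_{a,c}(z_a-c)^{\beta N_c}$, $\mathbf R=\prod_aR(z_a)$ and $\mathbf R_a=\prod_{b\ne a}R(z_b)$. Then
\[
P(D)=\oint\Psi\mathbf R .
\]
Identities for $P(D)$ may be derived from \eqref{stokes} with $\beta$ and the $N_c$ generic and the $y_c$ free, and then specialized. For example, taking all $F_a$ equal shows that $P(D)$ is unchanged when $x$ and all the points $c$ are translated by one scalar.

\begin{lemma}\label{lem:pad}
Let $D$ be a datum of regular type.
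\begin{enumerate}
\item[i)] If $P(D)|_{y_c=0}=0$ for some $c$, then $D$ is null.
\item[ii)] If $D$ is null and $E'\subset E$ is an $x$-stable graded subspace, then $(E',x,(N_c))$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $\square$ be the invariant Laplacian on $\cO(E)$. It is the second order operator with
\[
\square(\xi A\eta)=\str A,\qquad
\square(\xi A\eta\cdot\xi B\eta)=\str A\,\xi B\eta+\str B\,\xi A\eta+\xi(AB+BA)\eta
\]
for even $A,B$. The operator $y\partial_y^2+\nu\partial_y$ is well defined on $A(\nu)$. Put $f=\square+\sum_c(y_c\partial_{y_c}^2+\nu_c\partial_{y_c})$. The resolvent identity gives
\[
f\mathbf R=\sum_a\Big(\sum_c\frac{N_c}{z_a-c}+\sum_{b\ne a}\frac2{z_a-z_b}\Big)\mathbf R_a
=\kappa\,\Psi^{-1}\sum_a\partial_{z_a}(\Psi\mathbf R_a).
\]
Hence $fP(D)=0$. Write $P(D)=\sum_i P_iy_c^i$, and let $f'$ be the part of $f$ not involving $y_c$. Whenever $y_c^{i+1}\ne0$ in $A(\nu_c)$, we have $i+\nu_c\ne0$ and
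\[
f'P_i+(i+1)(i+\nu_c)P_{i+1}=0 .
\]
So $P_0=0$ implies $P(D)=0$.

ii) We may shrink one generalized eigenspace $E(c)$ at a time. In $P(D)=0$, restrict $\eta$ to $E'$ and put $y_c=0$. Then apply i) to the new datum.
\end{proof}

\subsection{Interpolation of singular vectors}

\begin{theorem}\label{thm:sing}
Let $j,w\in\N$ satisfy $w\kappa=N+j-1$, and let $(j,w-1)$ be regular. If $D$ is the datum of a point $x\in X_\kappa(E)$, then $\bar P(D)\in\xi\eta\,\cO(E)$.
\end{theorem}

\begin{proof}
Let $\cH(E)$ be the component of bidegree $(j,j)$ in $\cO(E)/(\xi\eta)$. We construct a singular element of $\V^\kappa(E)_{jw}\otimes\cH(E)$ whose symbol is a non-zero multiple of $x\mapsto\bar P(D)$. Its coefficients lie in $\I$, so this suffices.

\smallskip
\emph{Step 1: symbols in large rank.} Let $E=\C^{\ell|0}$ with $\ell>j^2w+2$, and let $\kappa=(\ell+j-1)/w$. Then $\cH=\cH(E)$ is the self-dual simple module of highest weight $j\theta$, where $\theta$ is the highest root. The symbol of an invariant singular element of $\V^\kappa(E)_{jw}\otimes\cH$ is an equivariant polynomial map $S\colon\g\to\cH$ of degree $jw$. By \cite[Lemma 2.1]{ADS} (see also \cite[Proposition 2.3]{Jin}), its restriction to $x=\diag(c_1,\dots,c_\ell)$ satisfies
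\begin{equation}\label{radial}
\kappa\,\partial_{c_i}S=\sum_{l\ne i}\frac{\Omega_{il}S}{c_i-c_l},\qquad\Omega_{il}=E_{il}E_{li}.
\end{equation}

We claim that an equivariant solution of degree $jw$ is unique up to a scalar. The value $S(E_{11})$ lies in the line $\cH^{GL_{\ell-1}}$. Suppose that it is zero while $S\ne0$. Let $S_d$, with $d\ge1$, be the lowest non-zero homogeneous term of $S(1,c_2,\dots,c_\ell)$. Then \eqref{radial} gives
\[
\kappa d\,S_d=\sum_{2\le i<l}\Omega_{il}S_d .
\]
By the branching rule, the eigenvalues of this half Casimir operator on the zero weight space are $i(\ell+i-2)$ with $0\le i\le j$. Hence
\[
d=iw-\frac{iw(j-i+1)}{\ell+j-1}\qquad\text{for some }1\le i\le j.
\]
This is not an integer, which proves the claim.

Next, $P(D)$ solves \eqref{radial}. Put $u_i=\xi_i\eta_i$, so that $R(z)=\sum_i u_i/(z-c_i)$. On functions of the $u_i$ we have $\Omega_{il}=-(\partial_{u_i}-\partial_{u_l})u_iu_l(\partial_{u_i}-\partial_{u_l})$. Partial fractions give
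\[
\sum_{l\ne i}\frac{\Omega_{il}\mathbf R}{c_i-c_l}
=\sum_a\frac{\mathbf R_a}{z_a-c_i}\big(\kappa u_i\,\partial_{z_a}\log\Psi-R(z_a)\big).
\]
This yields the identity of \cite{SV}, \cite[(14)]{Jin}, namely
\[
\Big(\kappa\partial_{c_i}-\sum_{l\ne i}\frac{\Omega_{il}}{c_i-c_l}\Big)\Psi\mathbf R
=-\kappa\sum_a\partial_{z_a}\Big(\frac{u_i\Psi\mathbf R_a}{z_a-c_i}\Big),
\]
and \eqref{stokes} applies. We conclude that $S$ is a multiple of the class of $\bar P(D)$ in $\cH$.

\smallskip
\emph{Step 2: interpolation.} For any $E$, identify $\V^\kappa(E)$ with the symmetric algebra of the negative modes by symmetrization. Let $J_i$ be the matrix formed by the modes of index $-i$, so that $J_1$ has symbol $x$. A \emph{trace monomial} is a product of factors $\str(J_{i_1}\cdots J_{i_s})$ and of exactly $j$ factors $\xi J_{i_1}\cdots J_{i_s}\eta$. We require $s\ge1$ in every factor, and total degree $jw$.

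A trace monomial defines an invariant element of $\V^\kappa(E)_{jw}\otimes\cH(E)$ for every $E$. By the fundamental theorems of invariant theory, the trace monomials form a basis of the invariants for $E=\C^{\ell|0}$ with $\ell\gg0$. By restriction to the even part, they are linearly independent whenever $m\gg0$.

A positive mode $a_i$ sends a trace monomial to a combination of similar monomials containing the matrix $a$ once. The coefficients are computed by contracting tensors. So they are universal polynomials in $\kappa$ and $\sdim E$. Substitute $\sdim E=\ell$ and $\kappa=(\ell+j-1)/w$. We obtain a finite linear system over $\C[\ell]$. Its solutions give singular elements for every superspace of superdimension $\ell$. For $E=\C^{\ell|0}$ with $\ell\gg0$, they give all invariant singular elements.

Suppose that $\ell\ge2$ and that $\ell+j-1$ is coprime to $w$. Then $(\ell+j-1)/w$ is an admissible shifted level of $\mathfrak{sl}_\ell$. By \cite{KW}, the maximal ideal is generated by a non-zero singular vector of highest weight $j\theta$ and degree $jw$. So our system has a non-zero solution for infinitely many $\ell$, and hence over $\C[\ell]$. Choose a polynomial solution $v(\ell)$ with $v(N)\ne0$.

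For the datum of $x$ we have $\prod_c(1-c/z)^{\beta N_c}=\exp\big(-\beta\sum_i\str(x^i)z^{-i}/i\big)$. So, modulo $\xi\eta$, the polynomial $\bar P$ is a universal combination of trace monomials in $x$. Its coefficients are rational in $\ell$ and have no pole at $\ell=N$. The coefficient of $(\xi x^w\eta)^j$ is $1$. By Step 1,
\[
\sigma(v(\ell))=g(\ell)\,\bar P
\]
identically in $\ell$, where the polynomial $g$ is the coefficient of $(\xi J_1^w\eta)^j$ in $v$.

It remains to see that $g(N)\ne0$. Evaluate $v(N)$ on $E\oplus\C^{h|h}$ with $h\gg0$. Its coefficients span a non-zero space of singular vectors, stable under the zero modes. The ideal generated by this space is obtained by applying negative modes. If $g(N)=0$, this ideal has zero symbol, contrary to Corollary \ref{cor:symbol}.
\end{proof}

\subsection{Reduction of null data}

We call a point $c$ \emph{free} for a datum $D$ of type $(j,w)$ if $\ker(x-c)$ contains a non-zero even vector, or if $\nu_c\notin\{0,-1,\dots,1-j\}$. For $w\ge1$, let $D^c$ be the datum obtained by replacing $E$ with $(x-c)E$ and $N_c$ with $N_c-\kappa$. It has type $(j,w-1)$.

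\begin{lemma}\label{lem:step}
\begin{enumerate}
\item[i)] Let $w\ge1$, and let $D$ be null or as in Theorem \ref{thm:sing}. If $c$ is free, then $D^c$ is null.
\item[ii)] A null datum of type $(j,0)$ has no free point. In particular, $E$ is purely odd of dimension less than $j$, and all $N_c$ lie in $-\N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be free. Both $P(D)$ and $X_\kappa(E)$ are translation invariant, so we may assume $c=0$. If $\ker x$ contains a non-zero even vector, include it in a basis and let $\tau$ be the corresponding coordinate of $\eta$. Otherwise put $\tau=y_0$, which satisfies no relation in degrees at most $j$. In both cases $e_0$ has degree one in $\tau$, and its leading coefficient is not a zero divisor.

In particular $e_0^j\neq0$. This proves the first claim of ii). The others follow, because then all $\nu_c$ lie in $-\N_0$ and $\sum_c N_c=1-j$.

For i), we know that $\bar P(D)$ is a multiple of $e_0$. We have
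\[
zR(z)=e_0+\xi(z-x)^{-1}x\eta+\sum_{c'\ne0}\frac{c'y_{c'}}{z-c'} .
\]
Hence $\bar P(D)\equiv P'\pmod{e_0}$, where $P'$ is obtained from $P(D^0)|_{y_0=0}$ by the substitution
\[
(\xi,\eta,y_{c'})\mapsto(\xi|_{xE},\,x\eta,\,c'y_{c'}).
\]
This substitution is injective on polynomials. The element $P'$ is independent of $\tau$, and it is the product of $e_0$ with an element of degree less than $j$ in $\tau$. Comparing top powers of $\tau$ gives $P'=0$. Now apply Lemma \ref{lem:pad}\,i).
\end{proof}

Suppose that $\kappa=\pm p/q$ in lowest terms, that $w\ge q$, and that $c$ is a free point with $N_c\in\Z$. After $i$ applications of Lemma \ref{lem:step}\,i) at $c$, with $0<i<q$, the number $\nu_c$ is not an integer. So $c$ is still free, and we can apply the lemma $q$ times. We call this a \emph{round} at $c$. It produces a null datum, and it has the effect
\[
E\mapsto(x-c)^qE,\qquad N_c\mapsto N_c-q\kappa,\qquad w\mapsto w-q .
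\]
For purely odd spaces a free point may not exist, and we need one more argument.

\begin{lemma}\label{lem:odd}
Let $\kappa=-p/q$ in lowest terms, $j\le p$ and $q\mid w$. Let $(E,x,(N_c))$ be a null datum of type $(j,w)$. Suppose that $E$ is purely odd, that $N_c=0$ for $c\ne0$, and that $x^{w+q}=0$. Then $\rk x^w<j$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pad}\,i), a datum of type $(j,v)$ concentrated at $0$ is null if and only if $Q_{j,v}$ vanishes at $e_l=\xi x^l\eta$. This is a closed, conjugation invariant condition on $x$.

Suppose that $\rk x^w\ge j$. By Lemma \ref{lem:pad}\,ii), we may assume that the Jordan blocks of $x$ have sizes $w+j_i$, where $1\le j_i\le q$ and $\sum j_i=j$. By passing to the orbit closure, we may also assume that all $j_i$ lie in $\{h,h+1\}$ for some $h<q$.

We show by induction on $v$ that $Q_{j,v}$ is non-zero for the operator with Jordan blocks of sizes $v+j_i$. The case $v=w$ is then a contradiction. For $v=0$ the space has dimension $j$, so $e_0^j\ne0$. If $q\nmid v$, then $\nu_0\notin\Z$, and the inductive step is Lemma \ref{lem:step}\,i).

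Let $v\ge q$. In a Jordan basis, $e_l$ is a sum of terms $\pm\xi_a\eta_{a+l}$ with both indices in one block. The variables are odd, so $k$ such terms from a block of size $d$ can contribute at most $k(d-k)$ to the sum of the indices $l$. Consider a non-zero product of $j-1$ terms, of which $j_i-\delta_i$ come from the $i$-th block. Then $\sum\delta_i=1$, and the sum of the indices is at most
\[
\sum_i(j_i-\delta_i)(v+\delta_i)=(j-1)v+h+\sum_i\big((j_i-h)\delta_i-\delta_i^2\big)\le(j-1)v+h<jv .
\]
So every monomial of $Q_{j,v}$ containing $e_0$ vanishes. By \eqref{shift}, the value of $Q_{j,v}$ is $Q_{j,v-1}(e_1,e_2,\dots)$. This is non-zero by the inductive hypothesis applied to $xE$.
\end{proof}

\section{Associated varieties of simple affine vertex superalgebras}

We now combine the points of Section 2 with the equations of Section 3.

\subsection{Positive rational shifted levels}

Let $\kappa=p/q$ with $p,q\in\N$ coprime. All regularity assumptions below hold by \eqref{regular}.

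\begin{proposition}\label{prop:upper}
If $m,n\ge1$, then $X_\kappa(E)\subset\X_q(\bd_p(E))$.
\end{proposition}

\begin{proof}
Let $x\in X_\kappa(E)$. Suppose first that $N<p$. Apply Theorem \ref{thm:sing} with $(j,w)=(p-N+1,q)$, and make a round at an eigenvalue $c$ of $x$ on $E_{\bar0}$. By Lemma \ref{lem:step}\,ii), the space $(x-c)^qE$ is purely odd of dimension at most $\min(n,p-N)=n-n'$. Enlarge it to a stable odd subspace of dimension $n-n'$, and triangularize $x$ there. This gives the required flag.

From now on let $N-p=bp+r\ge0$.

\smallskip
\emph{Step 1: the odd block.} Let $c_1$ be an eigenvalue of $x$ on $E_{\bar1}$. By Lemma \ref{lem:basic}\,i), we may apply Theorem \ref{thm:sing} to $(\Pi E,-\kappa)$ with $(j,w)=(N-p+1,q)$. A round at $c_1$ shows that
\[
E'=(x-c_1)^qE
\]
is purely even of dimension at most $N-p$. Since $N-p<m$, the number $c_1$ is also an eigenvalue on $E_{\bar0}$.

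Put $N'_c=\sdim E(c)-p\,\delta_{c,c_1}$. These numbers sum to $N-p$, and $N'_c=\dim E'(c)$ for $c\ne c_1$. Therefore
\begin{equation}\label{r1}
\dim E'(c_1)\le N'_{c_1},
\end{equation}
and all $N'_c$ are non-negative. Let $r_c\in\{0,\dots,p-1\}$ be the residue of $N'_c$ modulo $p$.

\smallskip
\emph{Step 2: the minimal polynomial.} Let $b^+=\lceil(N-p)/p\rceil$ and $j=(b^++1)p-N+1$, so that $1\le j\le p$. Apply Theorem \ref{thm:sing} to $(E,\kappa)$ with $w=(b^++1)q$, and make a round at $c_1$. We obtain a null datum $(E',x,(N'_c))$ of type $(j,b^+q)$.

For a purely even space, every point with $N_c>0$ is free. Such a point exists as long as $w\ge q$, because then $\sum N_c\ge p-j+1>0$. Make rounds at such points until $w=0$. By Lemma \ref{lem:step}\,ii), the space is then zero and all $N_c$ are non-positive. So exactly $\lceil N'_c/p\rceil$ rounds were made at $c$. Consequently
\begin{equation}\label{r2}
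(x-c)^{q\lceil N'_c/p\rceil}E'(c)=0\qquad\text{for all }c,
\end{equation}
and $\sum_c\lceil N'_c/p\rceil=b^+$. If $r=0$, the last equality says that all $r_c$ vanish. If $r>0$, it says that
\begin{equation}\label{deficit}
\sum_{r_c\ne0}(p-r_c)=p-r .
\end{equation}

\smallskip
\emph{Step 3: the residual block.} Let $r>0$. Apply Theorem \ref{thm:sing} to $(\Pi E,-\kappa)$ with $(j,w)=(r+1,(b+1)q)$, and make a round at $c_1$. We obtain a null datum
\[
D^-=(\Pi E',x,(-N'_c))
\]
of type $(r+1,bq)$ for the level $-\kappa$.

Suppose that $r_c>r$ for some $c$. Replace the space of $D^-$ by zero, using Lemma \ref{lem:pad}\,ii). After any number of rounds at $c$ we have $\nu_c\equiv-r_c\pmod p$, so $c$ is free. After $b$ rounds this contradicts Lemma \ref{lem:step}\,ii). Hence $r_c\le r$ for all $c$. By \eqref{deficit}, there is exactly one point $c_0$ with $r_{c_0}\ne0$, and $N'_{c_0}=b_0p+r$ for some $b_0\in\N_0$.

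Now replace the space of $D^-$ by $\Pi E'(c_0)$. Make $N'_c/p$ rounds at each $c\ne c_0$. They are permitted, since $\nu_c\le-p<-r$ before each of them. The result is a null datum of type $(r+1,b_0q)$ concentrated at $c_0$. By \eqref{r2} and Lemma \ref{lem:odd},
\begin{equation}\label{r3}
\dim\,(x-c_0)^{b_0q}E'(c_0)\le r .
\end{equation}

\smallskip
\emph{Step 4: the flag.} For each $c$, form the decreasing list consisting of $p+n$ if $c=c_1$, then $\lfloor N'_c/p\rfloor$ copies of $p$, and then $r$ if $r>0$ and $c=c_0$. Its sum is $\dim E(c)_{\bar0}$. By \eqref{r1}, \eqref{r2} and \eqref{r3}, Lemma \ref{lem:flag} applies to $x-c$ on $E(c)_{\bar0}$. Since $(x-c_1)^q$ kills $E_{\bar1}$, we may add $E_{\bar1}$ to the subquotient of dimension $p+n$. Combining the flags for all $c$ shows that $x\in\X_q(\bd_p(E))$.
\end{proof}

\begin{theorem}\label{thm:main}
For all $m$ and $n$ we have $X_\kappa(E)=\X_q(\bd_p(E))$.
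\end{theorem}

\begin{proof}
The case $m=0$ is Lemma \ref{lem:basic}\,iii).

Let $n=0$ and $x\in X_\kappa(E)$. Put $\tilde E=\C^{p+1|1}\oplus E$, and choose a scalar $c$ which is not an eigenvalue of $x$. Propositions \ref{prop:ss} and \ref{prop:ind} give $c\oplus x\in X_\kappa(\tilde E)$. In the flag provided by Proposition \ref{prop:upper}, the subquotient of dimension $(p+1|1)$ has eigenvalue $c$ and exhausts $\tilde E(c)$. The remaining subquotients show that $x\in\X_q(\bd_p(E))$.

We prove the reverse inclusion for $n=0$ by induction on $m$. For $m\le p$ it is Proposition \ref{prop:nil}. For $m>p$, \cite[Theorem 1.1]{ADS} states that the associated variety for $\mathfrak{sl}_m$ at shifted level $p/q$ is not contained in the nilpotent cone. Taking a semisimple part, we find a non-scalar semisimple element $s\in X_\kappa(E)$. Let $E_i$ be its eigenspaces. By the inclusion just proved, at most one of their dimensions is not divisible by $p$. So the lists $\bd_p(E_i)$ together form $\bd_p(E)$. Proposition \ref{prop:ind} and the inductive hypothesis give $\X_q(\bd_p(E))\subset X_\kappa(E)$.

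Finally, let $m,n\ge1$, and write $E=E_1\oplus E_2$ as in Proposition \ref{prop:ss}. Proposition \ref{prop:nil} gives $X_\kappa(E_1)\supset\X_q((m'|n'))$. The space $E_2$ is purely even or purely odd, so $X_\kappa(E_2)=\X_q(\bd_p(E_2))$. Proposition \ref{prop:ind} now gives $\X_q(\bd_p(E))\subset X_\kappa(E)$. Proposition \ref{prop:upper} gives the opposite inclusion.
\end{proof}

Table \ref{tab} illustrates the theorem.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c||c|c|}
\hline
$p$&$\bd_p(E)$&$p$&$\bd_p(E)$\\\hline
$1$&$(2|1),(1|0)^4$&$4$&$(5|1),(1|0)$\\\hline
$2$&$(3|1),(2|0),(1|0)$&$5$&$(6|1)$\\\hline
$3$&$(4|1),(2|0)$&$\ge6$&$(6|0),(0|1)$\\\hline
\end{tabular}
\caption{Blocks of the associated variety for $\mathfrak{gl}(6|1)$}\label{tab}
\end{table}

\subsection{The critical level and quasi-lisse levels}

\begin{theorem}\label{thm:crit}
Let $m\ge n$. Then $x\in X_0(E)$ if and only if there is an $x$-stable subspace $E'$ of dimension $(N|0)$ such that $x$ is nilpotent on $E'$ and scalar on $E/E'$.
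\end{theorem}

\begin{proof}
For $n=0$, this is the known fact that the associated variety at the critical level is the nilpotent cone, see \cite{FG,Ar3}. Let $n\ge1$.

By Proposition \ref{prop:ss}, the cone $X_0(\C^{n|n})$ contains the scalars. The same proposition provides a point of $X_0(E)$ defining the decomposition $\C^{n|n}\oplus\C^{N|0}$. By Proposition \ref{prop:ind}, $X_0(E)$ contains the block diagonal elements of the stated form. Their conjugates are dense in the set of all such $x$.

Conversely, let $x\in X_0(E)$. In terms of the supertrace of $\Pi E$, we have $B_0(a,b)=N\str(ab)+\str a\str b$. Consider $a=\eta\xi$, with coefficients in $\cO(\Pi E)/(\xi\eta)$. It satisfies $\str a=0$ and $[[b,a],a]=-2\str(ab)a$. Hence
\[
b_i\,a_{-1}^j|0\rangle=\delta_{i1}\,j(N-j+1)\str(ab)\,a_{-1}^{j-1}|0\rangle\qquad(i\ge1).
\]
So $a_{-1}^{N+1}|0\rangle$ is singular, and $(\xi(x-c)\eta)^{N+1}$ is divisible by $\xi\eta$ for every $c$.

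Take $c$ to be an eigenvalue of $x$ on $E_{\bar1}$. Comparing powers of $\tau$ as in Lemma \ref{lem:step}, we get $(\xi(x-c)\eta)^{N+1}=0$ in $\cO(\Pi E)$. Thus $(x-c)E$ lies in a subspace $E'$ of dimension $(N|0)$. By \cite{MR}, $\V^0(E)$ contains central vectors with symbols $\str x^i$ for all $i\ge1$. Hence $\operatorname{tr}(x^i|_{E'})=\str x^i=0$, and $x$ is nilpotent on $E'$.
\end{proof}

A vertex superalgebra is \emph{quasi-lisse} if its associated variety has finitely many symplectic leaves \cite{AK,HLi}. In our setting this means that the variety consists of nilpotent matrices.

\begin{corollary}\label{cor:ql}
The variety $X_\kappa(E)$ is irreducible for all $m,n$ and $\kappa$. The same holds for $\mathfrak{sl}(m|n)$ with $m\ne n$. For $m>n\ge1$, the simple affine vertex superalgebra of $\mathfrak{sl}(m|n)$ of level $k$ is quasi-lisse exactly when $k=-N+N/q$ with $q\in\N$ coprime to $N$.
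\end{corollary}

\begin{proof}
Lemma \ref{lem:basic} and Theorems \ref{thm:main} and \ref{thm:crit} cover all levels, and each of the resulting varieties is irreducible. For $N\ne0$, the variety for $\mathfrak{sl}(m|n)$ is the projection of $X_\kappa(E)$ along the scalars, so it is irreducible too.

Let $m>n\ge1$. If $\kappa=0$ or $\kappa\notin\Q$, then $X_\kappa(E)$ has a non-scalar semisimple point. If $\kappa=\pm p/q$, it has no such point precisely when $\bd_p(E)$, respectively $\bd_p(\Pi E)$, has a single entry. By \eqref{list}, this happens only for $\kappa>0$ and $p=N$.
\end{proof}

\section{Free field realizations of simple affine vertex superalgebras}

We finish by deciding which parabolic realizations descend to the simple quotient.

\begin{theorem}\label{thm:ff}
Let $\kappa=p/q$ with $p,q\in\N$ coprime, and let $E=E_1\oplus\dots\oplus E_t$. The image of
\[
\bar\Phi\colon\V^\kappa(E)\to\M_{\mathfrak u}\otimes\V_\kappa(E_1)\otimes\dots\otimes\V_\kappa(E_t)
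\]
is simple if and only if the entries of $\bd_p(E)$ can be divided into $t$ groups with sums $\dim E_1,\dots,\dim E_t$.
\end{theorem}

\begin{proof}
Let $s$ define the decomposition. By Theorem \ref{thm:main}, the stated condition means that $s\in X_\kappa(E)$. If it holds, then $\bar\Phi(\I)=0$ by Proposition \ref{prop:ind}, and the image is $\V_\kappa(E)$. Conversely, suppose that the image is simple, so that $\bar\Phi(\I)=0$. By Lemma \ref{lem:basic}\,ii), the point $(0,0,s)$ lies in the associated variety of the target. Its image under $\mu$ is $s$, so $s\in X_\kappa(E)$.
\end{proof}

Let $q=1$. The algebra $\V_p(E_i)$ is a rank one Heisenberg algebra if $\sdim E_i=p$ or if $E_i$ is a line. So Theorem \ref{thm:ff} embeds $\V_p(E)$ into a $\beta\gamma bc$-system tensored with free bosons in two families: when $N\ge p$ and $r\le1$, and when $N<p\le m$.

\begin{remark}
For Lie algebras, \cite[Main Theorem A]{AFK} bounds the associated variety by the sheet closure of any parabolic for which the induced level on $[\mathfrak l,\mathfrak l]$ vanishes. The analogous statement is false for superalgebras. Take $E=\C^{2|1}\oplus\C^{2|1}$ and $\kappa=1$. The induced level vanishes on both copies of $\mathfrak{sl}(2|1)$. However, $X_1(E)=\X_1((3|2),(1|0))$, which is not contained in $\X_1((2|1),(2|1))$.
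\end{remark}

\end{document}
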